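\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}

\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Mod}{Mod}
\newcommand{\eps}{\varepsilon}
\newcommand{\cV}{\mathcal V}
\newcommand{\cF}{\mathcal F}

\title[Loewner carpets as group boundaries]{Hyperbolic groups with Loewner carpet boundaries and the construction of a harmonic chart}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, for all large $m$, the boundary of the Coxeter group $\langle s_1,\dots,s_4\mid s_i^2,\ (s_is_k)^m\rangle$ attains its Ahlfors regular conformal dimension and is quasisymmetric to a Loewner space. These boundaries are Sierpi\'nski carpets. The hyperbolic groups previously known to have Loewner boundaries act geometrically on rank one symmetric spaces or on Fuchsian buildings.

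The metric is obtained from one function, a limit of discrete $p$-harmonic functions at the critical exponent. We show that its oscillation along every small curve is comparable to its oscillation on a ball of the same size. The proof combines planarity with modulus estimates that remain uniform as the carpets degenerate to the Apollonian gasket.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Overview}
A compact metric space is a \emph{Loewner space} if it is Ahlfors $Q$-regular for some $Q>1$, and the $Q$-modulus of the curves joining two disjoint continua is bounded below by a positive function of their relative distance. Heinonen and Koskela \cite{HK} showed that such spaces support a Poincar\'e inequality and a theory of quasiconformal maps. Cheeger \cite{Che} equipped them with a differentiable structure.

One of the main purposes of this calculus is the study of boundaries of hyperbolic groups. The metric on such a boundary is only defined up to quasisymmetry, so one must first find a Loewner metric in its quasisymmetry class. Such a metric realizes the \emph{conformal dimension}, the infimum of the dimensions of the Ahlfors regular metrics in the class. Conversely, Bonk and Kleiner \cite{BoK05} proved that a metric which realizes this infimum is Loewner, provided the infimum exceeds one.

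Examples have been very hard to find. To our knowledge, the only ones are the boundaries of rank one symmetric spaces and those of Fuchsian buildings, the latter due to Bourdon and Pajot \cite{BP}. The question whether there are others has been raised repeatedly; see \cite{Kle}, \cite[\S1.1]{BK13} and \cite[\S1.1]{AE}. Bourdon and Kleiner \cite{BK13} proposed candidates by proving a combinatorial version of the Loewner property for certain Coxeter groups. Kleiner \cite{Kle} had conjectured that this property implies the existence of a Loewner metric. Anttila and Eriksson-Bique disproved the conjecture for self-similar spaces \cite{AE,AE2}, which left the Coxeter groups undecided.

In this paper we construct Loewner metrics for an infinite family of these groups. Our starting point is the curvewise description of charts by Eriksson-Bique and Soultanis \cite{ES}. There a chart is a map which does not degenerate along generic curves, and its dimension is at most the Hausdorff dimension. A Loewner space of dimension less than two therefore has charts consisting of a single function. We construct such a function before any metric is available, prove that it does not degenerate along \emph{any} curve, and then use it to define the metric.

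\subsection{Loewner carpets as group boundaries}
For $m\ge4$ let
\[
W_m=\langle s_1,s_2,s_3,s_4\mid s_i^2=1,\ (s_is_k)^m=1\text{ for }i\ne k\rangle .
\]
This group is hyperbolic and its boundary is a Sierpi\'nski carpet. It is among the first examples given in \cite[\S1.2]{BK13}. Let $Q_m$ be the conformal dimension of $\partial W_m$.

\begin{thm}\label{thm:main}
There are constants $m_0$ and $C$ such that, for every $m\ge m_0$, the boundary $\partial W_m$ is quasisymmetric to an Ahlfors $Q_m$-regular Loewner space, and $1<Q_m\le1+C/\log m$.
\end{thm}

The threshold $m_0$ comes from compactness arguments, and we do not estimate it.

\begin{cor}\label{cor:main}
There are infinitely many compact hyperbolic $3$-manifolds with non-empty totally geodesic boundary whose fundamental groups are pairwise not quasi-isometric and have Loewner boundaries. For the Loewner metric of dimension $Q$, the $Q$-weak differentiable structure is one-dimensional and agrees with Cheeger's.
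\end{cor}

\subsection{The harmonic chart}
We identify $\partial W_m$ with the limit set $X_m\subset S^2$ of a reflection group. In the next statement, balls and diameters refer to the spherical metric on $X_m$.

\begin{thm}\label{thm:chart}
For every large $m$ there are a continuous function $u\colon X_m\to[0,1]$, a finite measure $\nu$ on $X_m$, a ball $B(x_0,r_0)$ and a constant $C_m$ with the following property. If $x\in B(x_0,r_0)$, $0<r\le2r_0$, and $E\subset X_m$ is a path through $x$ with $\diam E\ge r$, then
\begin{align}
&0<\osc_{B(x,2r)}u\le C_m\osc_{E\cap B(x,r)}u,\label{eq:light}\\
&C_m^{-1}\nu(B(x,r))\le\big(\osc_{B(x,r)}u\big)^{Q_m}\le C_m\,\nu(B(x,r)).\label{eq:mass}
\end{align}
\end{thm}

Near $x_0$, the new distance between two points is the least oscillation of $u$ along a path joining them.

The proof uses the convergence of $X_m$ to the Apollonian gasket, which is a union of triangular cells touching at cusps. In Section \ref{sec:mod} we prove modulus estimates at the exponent $Q_m$ with constants independent of $m$. In Section \ref{sec:harm} they give a Harnack inequality for $u$, and rapid decay of $u$ inside cusps. In Section \ref{sec:nondeg} we first show that $u$ is not almost constant on any ball, since this would produce a planar drawing of $K_{3,3}$. Now suppose that $u$ is almost constant along a path, say almost zero. The path runs through two cusps of some cell, so $u$ is almost zero across both. Only one cusp remains, and hence $u$ essentially has one sign in the cell. By the Harnack inequality it is then almost zero on a ball, a contradiction.

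\subsection{Connections to earlier work}
The plan of building optimal metrics from harmonic functions and their energy measures is due to Kajino--Murugan \cite{KM} and Murugan--Shimizu \cite{MS}. Its model is Kigami's harmonic Sierpi\'nski gasket \cite{Kig}. The way we recover a metric from $u$ follows the Lipschitz light maps of Cheeger--Kleiner \cite{CK}. Loewner carpets without a group action were constructed in \cite{CE}, and attainment for Laakso-type spaces is studied in \cite{AER}.

Section \ref{sec:mod} adapts the multiplicativity and reflection arguments of \cite{BK13}, together with the choice of a ball of small mass from \cite{BoK05}. The new point there is uniformity in $m$. The logarithmic proof of the Harnack inequality is classical \cite{GLM}. Non-planarity of $K_{3,3}$ has been used for unique continuation on graphs in \cite{BCG}.

\section{Preliminaries}

We write $X=X_m$, $p=Q_m$ and $q=p/(p-1)$. We have $p>1$ by \cite{Mac}, and $p\le2\le q$ because $X$ is an Ahlfors regular subset of $S^2$. Throughout, $m$ is large, and \emph{constants do not depend on $m$} unless we say so.

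The spherical metric is $d$, the closed spherical discs are $D(x,r)$, and $B(x,r)=X\cap D(x,r)$. Balls are centred on $X$. The closed $r$-neighbourhood of $A$ in $X$ is $N_r(A)$. We identify paths with their images, so a connected finite union of paths is a path. Limits of sets are Hausdorff limits.

\subsection{The limit sets}
Let $e_1,\dots,e_4\in S^2$ be the vertices of a regular tetrahedron. For $4\le m\le\infty$ let $D_i$ be discs of equal radii centred at $e_i$, any two of which overlap in a lens of angle $\pi/m$. For $m=\infty$ they are tangent. The reflections in the circles $\partial D_i$ generate $W_m$. Let $G_m$ be the group generated by $W_m$ and the symmetries of the tetrahedron.

Let $O_i$ be the open disc centred at $-e_i$ whose boundary is orthogonal to $\partial D_k$ for $k\ne i$. In the ball model of hyperbolic space, the planes over these eight circles bound a polyhedron $\Pi_m$ containing the origin. For finite $m$ it is a compact truncated tetrahedron. Its faces over $\partial O_i$ and $\partial O_k$ are joined by a perpendicular edge of length $l_m$, where
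\[
\cosh l_m=\frac{\cos(\pi/m)}{2\cos(\pi/m)-1},\qquad\text{so that } l_m\simeq 1/m .
\]
As $m\to\infty$, these six edges tend to the vertices of the ideal octahedron $\Pi_\infty$.

The $W_m$-translates of $\Pi_m$ tile the convex hull of the limit set $X_m$. The components of $S^2\setminus X_m$ are the translates of the discs $O_i$, and we call them \emph{holes}. Any $x,y\in X$ are joined in $X$ by a path of length at most $2d(x,y)$: follow the geodesic and go around each hole along the shorter arc.

The set $X_\infty$ is the Apollonian gasket. Each $g\in G_\infty$, written as a word in the generators, is the limit of the corresponding elements $g_m\in G_m$. Thus every hole of $X_\infty$ is a limit of holes of $X_m$, and $X_m\to X_\infty$. In particular $\diam X\ge3$.

\begin{lemma}\label{lem:sep}
Distinct holes of radii at least $r$ are at distance at least $crm^{-2}$. Moreover $d(O_1,O_2)\simeq m^{-2}$.
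\end{lemma}

\begin{proof}
Take a geodesic segment between two distinct boundary planes of the convex hull, and fold it into $\Pi_m$ by reflections. Say it starts on the face over $\partial O_1$. The reflections $s_2,s_3,s_4$ preserve $O_1$, so the folded path must reach a face over $\partial D_1$ or over some $\partial O_k$ with $k\neq1$. Its length is therefore at least $c/m$. For discs with radii $\beta,\beta'$ at distance $t$, the distance $l$ between the planes satisfies
\[
\cosh l-1=\frac{\cos(\beta+\beta')-\cos(\beta+\beta'+t)}{\sin\beta\sin\beta'} .
\]
Both claims follow.
\end{proof}

\subsection{Thick balls}
A ball $B(x,r)$ with $r\le1/2$ is \emph{$K$-thick} if some $g\in G_m$ satisfies
\[
K^{-1}d(y,z)/r\le d(gy,gz)\le K\,d(y,z)/r\qquad\text{for all }y,z\in D(x,100r).
\]
In that case $B(x,r/100)$ is $100K$-thick. Let $\cF(x,r)$ be the family of paths in $X$ that meet $B(x,r)$ and have diameter at least $r$. Each of them has a subpath in $B(x,2r)$ belonging to the same family.

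\begin{lemma}\label{lem:thick}
There is $K_0$ such that the following holds for all $r\le1/2$. Let $\sigma_r(y)$ be the minimum of $r$ and the second smallest distance from $y$ to a hole of radius at least $r/4$.
\begin{enumerate}
\item The function $\sigma_r$ is $1$-Lipschitz, $rm^{-3}\le\sigma_r\le r$, and $B(y,\sigma_r(y))$ is $K_0$-thick for every $y\in X$.
\item For each $x\in X$ there are at most $C$ balls, $K_0$-thick and with radii in $[rm^{-3},r]$, such that every path in $\cF(x,r)$ meets one of them.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\delta>0$ be small. Cut off the six cusps of $\Pi_\infty$ by planes, with cross-sections of diameter less than $\delta$. For large $m$ the same planes cut six polyhedra from $\Pi_m$. Each is the convex hull of a cross-section and an edge of length $l_m$. The distance to a plane is a convex function. Hence every point of the convex hull of $X$ lies within $C(\delta)$ of the orbit of the origin, or within $\delta$ of two distinct boundary planes.

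Given $B(x,s)$ with $s\le 1/2$, choose $x'\in X$ with $d(x,x')=s$. Let $z$ be the point of the hyperbolic geodesic $xx'$ nearest to the origin. A M\"obius map $f$ taking $z$ to the origin multiplies distances in $D(x,200s)$ by $\simeq1/s$. If $z$ is near the orbit, then $B(x,s)$ is $K_0$-thick with $K_0=K_0(\delta)$. Otherwise $f$ takes two holes $a,b$ to disjoint discs of radii at least $\pi/2-C\delta$. Fixing $\delta$ small, we obtain in the second case that
\begin{equation}\label{eq:thin}
\text{every point of $D(x,10s)\setminus(a\cup b)$ is within $s/100$ of both $a$ and $b$.}
\end{equation}
It follows that $a$ and $b$ have radii at least $s/4$, and that no other hole of radius at least $s/4$ meets $D(x,9s)$.

The Lipschitz bound in (1) is clear, and the lower bound follows from Lemma \ref{lem:sep}. Let $s=\sigma_r(y)$, and suppose \eqref{eq:thin} holds for $B(y,s)$. If $s=r$, then $a,b$ have radii at least $r/4$. If $s<r$, then two holes of radii at least $r/4$ lie within $s$ of $y$, and they must be $a$ and $b$. In both cases $\sigma_r(y)\le s/100$, a contradiction.

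For (2), use $B(x,r)$ itself if it is $K_0$-thick. Otherwise \eqref{eq:thin} holds with $s=r$. Take boundedly many points $y_i$ that are $r/20$-dense in $\partial a\cap D(x,5r)$. The shortest segments from the $y_i$ to $b$ have lengths $\sigma_r(y_i)$. They cut the band between $a$ and $b$ so that the pieces meeting $D(x,2r)$ have diameter less than $r$. Every path in $\cF(x,r)$ therefore meets some $B(y_i,\sigma_r(y_i))$.
\end{proof}

\subsection{Cells of the gasket}\label{sec:cells}
A \emph{cell} is a set $\Delta=X_\infty\cap gD_1$ with $g\in G_\infty$. Its \emph{vertices} are the three points of $X_\infty\cap\partial(gD_1)$. Its \emph{sides} are the three arcs of boundaries of holes that join the vertices inside $\Delta$. The group $G_\infty$ acts transitively on cells with ordered vertices. The vertices of $X_\infty\cap D_1$ are at mutual distance $\pi/2$.

A \emph{subdivision} is obtained from the four cells $X_\infty\cap D_i$ by repeatedly replacing a cell by its three subcells. Its cells can be made arbitrarily small. They meet only in vertices, and each vertex lies in exactly two of them. The vertices and sides of a subdivision form a $3$-connected graph. Indeed, the first graph is the octahedron, and each replacement subdivides the sides of a triangle and joins the three new vertices.

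A vertex $\tau$ is the point of tangency of two holes. Near $\tau$ the gasket lies in the two opposite \emph{horns} between these holes, and each horn meets $\partial D(\tau,R)$ in an arc of length $O(R^2)$. A continuum $Z\subset X_\infty$ \emph{passes} $\tau$ if each of the two closed horns contains a non-degenerate subcontinuum of $Z$ containing $\tau$. This notion is $G_\infty$-invariant.

Fix a subdivision and small disjoint discs $U_\tau=D(\tau,R)$ about its vertices. For large $m$, the part of $X_m$ outside the interiors of these discs splits into disjoint compact \emph{pieces} $P_\Delta$, one near each cell. A path \emph{crosses} $U_\tau$ if it has a subpath in $U_\tau$ joining the two pieces adjacent to $\tau$. If paths in $X_m$ cross $U_\tau$ and converge as $m\to\infty$, then their limit passes $\tau$.

\begin{lemma}\label{lem:cross}
Suppose the cells have diameter less than $\eta/10$, $R$ is small, and $m$ is large. Then every path in $X_m$ of diameter at least $\eta$ has a subpath which lies in the union of some $P_\Delta$ and its three adjacent discs, and which crosses two of these discs.
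\end{lemma}

\begin{proof}
The path moves from one piece to another only by crossing a disc, and it does so finitely often. Its diameter forces it to cross two different discs. Take two consecutive crossings of different discs, together with the part of the path between them.
\end{proof}

\subsection{Combinatorial modulus}
For $0<\eps\le1$ let $\cV_\eps$ consist of the discs of radius $\eps$ centred at a maximal $\eps$-separated subset of $X$. A \emph{weight of mesh $\eps$} is a function $\rho\colon\cV_\eps\to[0,\infty)$. For $A\subset X$ put
\[
\ell_\rho(A)=\sum_{V\cap A\ne\emptyset}\rho(V),\qquad \|\rho\|_A=\Big(\sum_{V\cap A\ne\emptyset}\rho(V)^p\Big)^{1/p},\qquad\|\rho\|=\|\rho\|_X .
\]
We use the same notation for the covers $g\cV_\eps$ with $g\in G_m$. A weight is \emph{admissible} for a path family $\cF$ if $\ell_\rho\ge1$ on $\cF$, and $\Mod_\eps\cF$ is the least value of $\|\rho\|^p$ among admissible weights. Equivalently, $(\Mod_\eps\cF)^{-1/p}$ is the least $L$ such that for every weight $\rho$ some $\gamma\in\cF$ has $\ell_\rho(\gamma)\le L\|\rho\|$. Set
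\[
M(n)=\Mod_{1/n}\{\gamma:\diam\gamma\ge1\}\quad(n\ge1),\qquad M(n)=M(1)\quad(0<n<1).
\]
For bounded $n$ we have $M(n)\simeq1$.

Suppose that on a set $A\subset X$ an element $g\in G_m$ multiplies distances by $\eps'/\eps$, up to a factor $K$. A weight $\rho$ of mesh $\eps'$ pulls back to the weight $\rho^g(V)=\ell_\rho(g(V\cap A))$ of mesh $\eps$. It satisfies $\|\rho^g\|\le C(K)\|\rho\|$ and $\ell_\rho(g\gamma)\le\ell_{\rho^g}(\gamma)$ for $\gamma\subset A$. Hence $\Mod_{\eps'}(g\cF)\simeq\Mod_\eps\cF$ for families in $A$, with constants depending on $K$.

By Lemma \ref{lem:cross}, every path of diameter at least $\eta$ is taken to a path of diameter at least $1$ by one of finitely many maps $g_m$. For $m\ge m(\eta)$ this gives the first of the inequalities
\begin{equation}\label{eq:compare}
\Mod_{1/n}\{\diam\gamma\ge\eta\}\le C(\eta)M(n),\qquad \Mod_{s/n}\cF(y,s)\le CM(n).
\end{equation}
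The second holds for $K_0$-thick balls $B(y,s)$, and follows from the first.

We use the following characterization of the conformal dimension, due to Keith--Kleiner and Carrasco Piaggio; see \cite[Corollary 1.4]{Car} and \cite[\S1.3 and \S3]{BK13}. \emph{For fixed $m$ and all sufficiently small $\delta>0$, the numbers $\Mod_\eps\{\diam\gamma\ge\delta\}$ are bounded away from zero. If $p$ is replaced by a larger exponent, they tend to zero with $\eps$.} Since $\cV_\eps$ has at most $C\eps^{-2}$ elements, H\"older's inequality shows that, for fixed $m$,
\begin{equation}\label{eq:subpoly}
M(n)=O(n^\alpha)\quad\text{for every }\alpha>0 .
\end{equation}

\section{Uniform modulus estimates}\label{sec:mod}

For $n\ge1$ let $\Psi(n)$ be the supremum of $\Mod_{r/n}\cF(x,r)$ over $x\in X$ and $r\le1/2$. Let $\Phi(n)$ be the least constant with the following property. If $r\le1/2$, the paths $E,F$ have diameter at least $r$ and meet $B(x,10r)$, and $\rho$ has mesh $r/n$, then some path $\gamma\subset B(x,30r)$ joins $E$ to $F$ and satisfies $\ell_\rho(\gamma)\le\Phi(n)\|\rho\|_{B(x,30r)}$. Put $\Phi^*(n)=\sup_{1\le k\le n}\Phi(k)$.

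\begin{thm}\label{thm:uniform}
There is $C$ such that $\Phi(n)\le C$ and $\Psi(n)\le C$ for all large $m$ and all $n\ge1$.
\end{thm}

\subsection{Chains of balls}
Let $\rho$ be a weight on a cover by discs of radius at most $s\le1/2$. We call $B(y,s)$ \emph{$L$-joined} if any two paths of diameter at least $s$ that meet $B(y,5s)$ are joined by a path $\gamma\subset B(y,40s)$ with $\ell_\rho(\gamma)\le L\|\rho\|_{B(y,40s)}$.

\begin{lemma}\label{lem:chain}
Let $\rho$ be a weight.
\begin{enumerate}
\item Let $B_i=B(y_i,r_i)$ be finitely many $L$-joined balls such that $|r_i-r_k|\le d(y_i,y_k)/100$ and $d(y_i,y_k)\ge\min(r_i,r_k)$ for $i\ne k$. Then there are paths $S_i\subset B(y_i,50r_i)$ meeting $B_i$, such that $S_i$ meets $S_k$ whenever $B_i$ meets $B_k$, and $\sum_i\ell_\rho(S_i)^p\le CL^p\|\rho\|^p$.
\item Let $J$ be a path and let $s\colon J\to(0,1/2]$ be $\frac1{100}$-Lipschitz with $s\ge m^{-4}\diam J$. Suppose every $B(y,s(y))$ is $L$-joined. If paths $E,F$ of diameter at least $\max s$ meet $J$, then they are joined by a path $\gamma\subset N_{50\max s}(J)$ with $\ell_\rho(\gamma)\le CLm^{8/q}\|\rho\|$.
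\end{enumerate}
\end{lemma}

\begin{proof}
(1) Choose two paths of diameter at least $r_i$, one in $B_i$ and one at distance between $2r_i$ and $3r_i$ from $y_i$. Joining them gives a path $\gamma_i$ of diameter at least $r_i$ that meets $B_i$. If $B_i$ meets $B_k$, join $\gamma_i$ to $\gamma_k$ using the smaller ball. Let $S_i$ be the union of $\gamma_i$ and these connections. The estimate follows since the balls $B(y_i,50r_i)$ have bounded overlap, and each $B_i$ meets boundedly many $B_k$.

(2) Cover $J$ by choosing balls $B(y_i,s(y_i))$ one at a time, each centred at a point not yet covered. This uses at most $Cm^8$ balls, and (1) applies. Join $E$ to $\gamma_i$ for one ball $B_i$ that meets $E$, and do the same for $F$. Take the union of all the paths and apply H\"older's inequality.
\end{proof}

\begin{lemma}\label{lem:basic}
The following estimates hold.
\begin{enumerate}
\item $\Phi(n)\le Cn^{1/q}$ for $n\ge1$, and $\Phi(n)\ge c$ for $n\ge2$.
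\item $M(n')\le C(n/n')^{p-1}M(n)$ for $0<n'\le n$.
\item $m^{p-1}\le C$. Moreover $M(n)\ge c$ and $\Psi(n)\le CM(n)$ for $n\ge1$.
\end{enumerate}
\end{lemma}

\begin{proof}
In the definition of $\Phi(n)$, the paths $E$ and $F$ are joined in $B(x,20r)$ by a path of length at most $40r$. It meets at most $Cn$ discs, so $\Phi(n)\le Cn^{1/q}$.

Let $\rho$ have mesh $\eps/k$. Apply Lemma \ref{lem:chain}(1) to the balls of $\cV_\eps$ with $L=\Phi(k)$, and define a weight of mesh $\eps$ by $V\mapsto\ell_\rho(S_V)$. For a path $\gamma$, the union of the $S_V$ with $V\cap\gamma\ne\emptyset$ is a path of diameter at least $\diam\gamma-4\eps$. Thus
\begin{equation}\label{eq:refine}
\Mod_\eps\{\diam\gamma\ge\delta\}\le C\Phi(k)^p\Mod_{\eps/k}\{\diam\gamma\ge\delta-4\eps\}.
\end{equation}
Suppose $C\Phi(k)^p<1$ for some $k\ge2$. Iterating \eqref{eq:refine} from $\eps=1/100$ and $\delta=2$ shows that $M(100k^i)$ grows exponentially in $i$, contrary to \eqref{eq:subpoly}. This proves (1). For $n'\ge8$, claim (2) follows from \eqref{eq:refine}, (1) and \eqref{eq:compare}. The remaining case follows since $M\simeq1$ on $(0,8]$.

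Next we show that $\Psi(nk)\le C\Psi(n)\Psi(k)$. Let $\rho$ be optimal for $\cF(x,r)$ at mesh $\eps=r/n$. For $V=D(y,\eps)\in\cV_\eps$ let $\rho_V$ be optimal for $\cF(y,\eps)$ at mesh $\eps/k$. It vanishes on discs that miss $B(y,2\eps)$. The weight $\sum_V\rho(V)\rho_V$ is admissible for $\cF(x,r)$, and bounded overlap gives the inequality. If $C\Psi(n)<1$ for some $n\ge2$, then $\Psi(n^i)\to0$. This contradicts the characterization of $p$, because $\{\diam\gamma\ge\delta\}$ is a finite union of families $\cF(x,\delta)$. So $\Psi(n)\ge c$ for $n\ge2$.

By Lemma \ref{lem:thick}(2), the family $\cF(x,r)$ is covered by boundedly many families $\cF(y,s)$ with $B(y,s)$ thick and $rm^{-3}\le s\le r$. At mesh $r/n$ each has modulus at most $CM(ns/r)$, by \eqref{eq:compare}; this is trivial if $ns/r<1$. Now (2) gives
\begin{equation}\label{eq:psiM}
\Psi(n)\le Cm^{3(p-1)}M(n).
\end{equation}
In particular $\inf_nM(n)>0$ for each $m$, and it remains to bound $m^{p-1}$.

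Fix a subdivision as in Lemma \ref{lem:cross} with $\eta=1$. At each vertex $\tau$ there are two holes $a,b$ of $X_m$ with radii $\simeq1$ and $d(a,b)\simeq m^{-2}$. On the arc of $\partial a$ of length $1/m$ nearest to $b$, choose $\simeq m$ points $y$ spaced $m^{-2}$ apart. For a small fixed $r$ they satisfy $\sigma_r(y)=d(y,b)\simeq m^{-2}$. Hence the balls $B(y,d(y,b))$ are $K_0$-thick, and a path crossing $U_\tau$ meets all of them. Average the optimal weights for the families $\cF(y,d(y,b))$ over these $y$, and sum over $\tau$. By bounded overlap and \eqref{eq:compare},
\[
M(m^2n)\le Cm^{1-p}M(n)\qquad(n\ge1).
\]
Since $\inf_nM(n)>0$, we conclude that $m^{p-1}\le C$. The rest of (3) follows from \eqref{eq:psiM}.
\end{proof}

Explicit bounds of the form $Q_m\le1+C/\log m$ were obtained in \cite{BK15} using $\ell_p$-cohomology.

\subsection{Proof of Theorem \ref{thm:uniform}}
We join two paths by translates of a single short path. Consecutive translates need not meet. However, they run through a common horn, where there are many places to connect them.

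\begin{lemma}\label{lem:macro}
For $\eta,\lambda\in(0,1)$ there is $C=C(\eta,\lambda)$ such that the following holds for $m\ge m(\eta,\lambda)$ and $n\ge1$. Let $E,F$ be paths of diameter at least $\eta$ that meet a path $J$, and let $\rho$ have mesh $1/n$. Then $E$ and $F$ are joined by a path $\gamma\subset N_\eta(J)$ with
\[
\ell_\rho(\gamma)\le\big(CM(n)^{-1/p}+\lambda\Phi^*(n)\big)\|\rho\| .
\]
\end{lemma}

\begin{proof}
Otherwise there is a sequence of counterexamples with $m\to\infty$, $C\to\infty$ and $\|\rho\|=1$. We suppress the index and pass to subsequences freely. We have $n\to\infty$, since for bounded $n$ the path $J$ itself would do. Replace $E$ and $F$ by subpaths in $N_{\eta/2}(J)$ that meet $J$ and have diameter at least $\eta/2$.

Fix a subdivision with cells of diameter less than $\eta/20$. Choose a finite set $\mathcal G\subset G_\infty$ containing an element taking any cell of the subdivision to any other, with any prescribed matching of vertices. Apply the definition of $M(n)$ to the sum of the weights $\rho^{g_m}$, $g\in\mathcal G$. This gives a path $\beta$ with $\diam\beta\ge1$ and
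\[
\ell_\rho(g_m\beta)\le C(\eta)M(n)^{-1/p}\qquad\text{for all }g\in\mathcal G .
\]
By Lemma \ref{lem:cross}, subpaths of $\beta$ converge to a continuum that passes two vertices of a cell and lies as close to this cell as we prescribe. Now apply $\mathcal G$. For every cell $\Delta$ and every pair of its vertices we obtain paths of $\rho$-length at most $C(\eta)M(n)^{-1/p}$, whose limit passes both vertices and lies within $\eta/20$ of $\Delta$.

By Lemma \ref{lem:cross} again, the limits of $E$ and $F$ each pass a vertex. The cells meeting the limit of $E\cup J\cup F$ have connected union. We thus obtain paths $E=\beta_0,\beta_1,\dots,\beta_N=F$ in $N_{3\eta/4}(J)$, with $N\le N(\eta)$, such that consecutive limits pass a common vertex and the intermediate paths satisfy the above length bound.

Suppose the limits of $\beta_i$ and $\beta_{i+1}$ pass $\tau$. Fix an integer $k$ with $Nk^{-1/2}\le\lambda$, then a small $R$, and put $r=R/(100k)$. Both limits meet the same horn at each of the distances $R(1+h/k)$ from $\tau$, $h=1,\dots,k$. There the width of the horn is $O(R^2)$, which is less than $r$. For large $m$ we get $k$ balls $B(x_h,10r)$, each meeting $\beta_i$ and $\beta_{i+1}$, whose centres are at least $90r$ apart. One of them has $\|\rho\|_{B(x_h,30r)}\le k^{-1/p}\le k^{-1/2}$. In this ball we join $\beta_i$ to $\beta_{i+1}$ with $\rho$-length at most $\Phi(rn)k^{-1/2}$.

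The intermediate paths and the $N$ connections form a path in $N_\eta(J)$ from $E$ to $F$. Its $\rho$-length is at most $NC(\eta)M(n)^{-1/p}+\lambda\Phi^*(n)$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:uniform}]
Let $\lambda>0$ and $m\ge m(\lambda)$. Consider a $100K_0$-thick ball $B(y,s)$ and a weight of mesh $s/n'$ with $n'\ge1$. Two paths meeting $B(y,5s)$ are joined by a path $J\subset B(y,10s)$. Move this configuration to unit scale by the group element in the definition of thickness, apply Lemma \ref{lem:macro} with a small absolute $\eta$, and move back. This shows that $B(y,s)$ is $L$-joined with $L=C(\lambda)M(n')^{-1/p}+C\lambda\Phi^*(n')$.

Now let $x,r,E,F,\rho$ be as in the definition of $\Phi(n)$, with $n\ge m^4$. Join $E$ to $F$ by a path $J\subset B(x,20r)$, and apply Lemma \ref{lem:chain}(2) with $s=\sigma_r/100$. The numbers $n'$ that occur lie in $[n/m^4,n]$. Using Lemma \ref{lem:basic}(2),(3) and renaming $\lambda$, we get
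\begin{equation}\label{eq:key}
\Phi(n)\le C(\lambda)M(n/m^4)^{-1/p}+\lambda\Phi^*(n).
\end{equation}
This also holds for $n<m^4$, since then $\Phi(n)\le Cm^{4/q}\le C$.

First take $\lambda=1/2$. Since $M\ge c$ and $\Phi^*(n)<\infty$, inequality \eqref{eq:key} gives $\Phi^*\le C_1$ for an absolute constant $C_1$. Next take $\lambda=c/(2C_1)$, where $c$ is the lower bound in Lemma \ref{lem:basic}(1). Applied to $m^4n$, inequality \eqref{eq:key} gives $c/2\le C(\lambda)M(n)^{-1/p}$. Hence $M\le C$, and $\Psi\le C$ by Lemma \ref{lem:basic}(3).
\end{proof}

\subsection{Energy estimates}
Let $\Gamma_\eps$ be the metric graph whose vertices are the centres of the discs in $\cV_\eps$, with an edge of length one between centres at distance at most $2\eps$. It is connected and has bounded degree. We say that $\Gamma_\eps$ is \emph{in position} $g\in G_m$ when each vertex $y$ is placed at $gy$, and each point of an edge is placed with a nearest endpoint. Diameters of subsets of $\Gamma_\eps$, and integrals over balls, refer to this placement. Derivatives and integrals are taken along the edges.

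\begin{prop}\label{prop:energy}
Let $\Gamma_\eps$ be in position $g$, let $x\in X$ and $r\le1/4$, and let $\eps$ be small in terms of $m$, $g$ and $r$. For $g=\mathrm{id}$ it suffices that $\eps\le cr$.
\begin{enumerate}
\item Let $E,F\subset\Gamma_\eps$ be connected sets of diameter at least $r$ that meet $B(x,r)$. If $f$ is Lipschitz, $f\le0$ on $E$ and $f\ge1$ on $F$, then $\int_{B(x,20r)}|f'|^p\ge c$.
\item There is a Lipschitz function $\varphi\colon\Gamma_\eps\to[0,1]$, equal to $1$ on $B(x,r)$ and to $0$ outside $B(x,3r)$, with $\int|\varphi'|^p\le C$.
\end{enumerate}
The constants do not depend on $g$.
\end{prop}

\begin{proof}
(1) Replace each edge of $\Gamma_\eps$ by a path in $X$ of length at most $4\eps$, and apply $g$. Then $E$ and $F$ become paths in $X$ of diameter at least $r/2$ meeting $B(x,2r)$. Define a weight on $g\cV_\eps$ by letting $\rho(gV)$ be the integral of $|f'|$ over the edges within a large fixed graph distance of the centre of $V$. Every path in $X$ from $E$ to $F$ has $\rho$-length at least $1$, and $\|\rho\|^p_{B(x,15r)}\le C\int_{B(x,20r)}|f'|^p$. It therefore suffices to join $E$ to $F$ with $\rho$-length at most $C\|\rho\|_{B(x,15r)}$. For $g=\mathrm{id}$ this is the bound on $\Phi$.

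In general, the conformal factor of $g^{-1}$ is $(1-|z|^2)/|y-z|^2$, where $z=|z|\xi$ with $|z|<1$ and $\xi\in S^2$. If $s\le c_1d(y,\xi)$ with $c_1$ small and absolute, then on $D(y,100s)$ the map $g^{-1}$ is a similarity up to a factor $1.1$, and its image is small. By Theorem \ref{thm:uniform}, the ball $B(y,s)$ is then $C$-joined, once $\eps$ is small.

Put $h=rm^{-3}$. Choose points of $E$ and $F$ in $B(x,3r)\setminus D(\xi,h)$, and join them by a path in $B(x,6r)$. If this path meets $D(\xi,h)$, we modify it between its first and last points on $\partial D(\xi,h)$. By Lemma \ref{lem:sep}, at most one hole of radius at least $r/10$ meets this circle. Follow an arc of the circle that avoids this hole, and go around every other hole along the part of its boundary outside $D(\xi,h)$. We obtain a path $J\subset B(x,8r)$ from $E$ to $F$ with $d(J,\xi)\ge h$. Set $\rho$ equal to zero on discs that miss $B(x,15r)$, and apply Lemma \ref{lem:chain}(2) with $s(y)=c_1\min\{r,d(y,\xi)\}$. Since $m^{8/q}\le C$, this gives the required path.

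(2) The preimages under $g$ of $D(x,3r/2)$ and $S^2\setminus D(x,2r)$ are discs. Inversive distance is M\"obius invariant, so their distance is at least $cs$, where $s$ is the smaller of their radii. The paths joining them thus lie in boundedly many families $\cF(y,cs)$. By the bound on $\Psi$ they have an admissible weight $\rho$ with $\|\rho\|\le C$. Give each edge of $\Gamma_\eps$ the $\rho$-length of the path that replaces it. The distance from the first disc for these edge lengths, truncated at $1$, defines $1-\varphi$.
\end{proof}

\section{Construction of the chart}\label{sec:harm}

Let the \emph{source} and the \emph{sink} of $\Gamma_\eps$ be the sets of vertices within $\eps$ of $\partial O_1$ and $\partial O_2$, respectively. For small $\eps$ they span disjoint connected subgraphs. Let $u_\eps$ minimize $\int|f'|^p$ among functions equal to $1$ on the source and $0$ on the sink. Then $0\le u_\eps\le1$, and $u_\eps$ is linear on edges and $p$-harmonic at all other vertices. By the maximum principle, for $t\in[0,1]$ the sets $\{u_\eps\ge t\}$ and $\{u_\eps\le t\}$ are connected.

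\begin{prop}\label{prop:u}
There is $C_0$ such that the following holds for large $m$, with $H=C_0^q$. Along a sequence $\eps\to0$, the functions $u_\eps$ converge uniformly to a continuous function $u\colon X\to[0,1]$, and the measures $|u_\eps'|^p$ converge weakly to a finite measure $\nu$. Let $v$ be one of the functions $u\circ g^{-1}$ or $1-u\circ g^{-1}$, with $g\in G_m$.
\begin{enumerate}
\item[(C)] For $t\in[0,1]$, the sets $\{v\ge t\}$ and $\{v\le t\}$ are non-empty and connected.
\item[(H)] Let $0\le s<T\le1$ and $r\le10^{-3}$. Suppose that $\{v>T\}$ meets $B(z,r)$ and has diameter greater than $2r$, and that $v(z)<s+(T-s)/H$. Then a continuum in $B(z,200r)\cap\{v\le T\}$ joins $z$ to $\{v\le s\}$.
\item[(G)] Let $0\le s<t<T\le1$, $R\le1/4$ and $\delta>0$ satisfy
\[
\frac{t-s}{T-s}>\Big(\frac{C_0\delta}{R}\Big)^{q-1}.
\]
Suppose that $v(z)>t$, that $\diam\{v<s\}>R$, and that every point of $B(z,R)$ is within $\delta$ of $\{v<s\}\cup\{v>T\}$. Then a continuum in $B(z,R)\cap\{v\ge s\}$ joins $z$ to $\{v\ge T\}$.
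\end{enumerate}
Moreover, let $\omega(x,r)=\osc_{B(x,r)}u$. If $r$ is small in terms of $m$, and $B(x,10r)$ misses $\partial O_1\cup\partial O_2$, then
\begin{gather}
\omega(x,r)\le(1-1/H)\,\omega(x,400r),\label{eq:decay}\\
\nu(B(x,r))\le C\omega(x,10r)^p,\qquad\omega(x,r)^p\le C\nu(B(x,50r)).\label{eq:nu}
\end{gather}
\end{prop}

\begin{proof}
We first prove discrete versions of (H) and (G), with $\Gamma_\eps$ in position $g$ and $\eps$ so small that Proposition \ref{prop:energy} applies. The same arguments work for $1-u_\eps$.

\smallskip\noindent\textbf{Step 1: the Harnack estimate.}
Let $s<T\le1$. Suppose $\{u_\eps\ge T\}$ meets $B(z,r)$ and has diameter at least $r$, and $u_\eps(z)<T$. Let $\Omega$ be the component of $z$ in $\{u_\eps<T\}\cap B(z,70r)$. Suppose $\Omega$ meets neither the sink nor $\{u_\eps\le s\}$. We claim that
\begin{equation}\label{eq:harnack}
u_\eps(z)-s\ge(T-s)/H .
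\end{equation}

Put $w=u_\eps-s$ on $\Omega$ and $w=T-s$ elsewhere. Inside $B(z,70r)$ this function is positive and $p$-superharmonic, since it is $p$-harmonic wherever it is below $T-s$. Take $\varphi$ from Proposition \ref{prop:energy}(2) for $B(z,20r)$. Testing with $\varphi^pw^{1-p}$ gives
\[
(p-1)\int\varphi^p|(\log w)'|^p\le p\int\varphi^{p-1}|(\log w)'|^{p-1}|\varphi'| ,
\]
and hence $\|\varphi(\log w)'\|_{L^p}\le q\|\varphi'\|_{L^p}\le Cq$.

A path from $z$ to the sink in $\{u_\eps\le u_\eps(z)\}$ stays in $\Omega$ until it leaves $B(z,70r)$, and it must leave this ball. Apply Proposition \ref{prop:energy}(1) to its initial part and to $\{u_\eps\ge T\}$. This gives $\log\big((T-s)/w(z)\big)\le Cq$, which is \eqref{eq:harnack}.

\smallskip\noindent\textbf{Step 2: the growth estimate.}
Assume the hypotheses of (G) for $u_\eps$, with $2\delta$ in the density condition. In particular $\delta<R/C_0$. Let $\Omega$ be the component of $z$ in $\{u_\eps>s\}\cap B(z,R)$. We claim that $\Omega$ meets $\{u_\eps\ge T\}$.

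If not, then $\Omega$ misses the source and the sink. So $w=(u_\eps-s)\chi_\Omega$ is $p$-subharmonic inside $B(z,R)$, and $0\le w\le T-s$. Testing with $\varphi^pw$, where $\varphi$ is the cutoff for $B(z,R/4)$, gives
\begin{equation}\label{eq:cacc}
\int_{B(z,R/4)}|w'|^p\le C(T-s)^p .
\end{equation}
Let $\bar w=\min\{w,t-s\}$, and test with $\varphi\bar w$, where $\varphi$ is now the cutoff for $B(z,R/12)$. By \eqref{eq:cacc},
\[
\int_{B(z,R/12)}|\bar w'|^p\le(t-s)\int|w'|^{p-1}|\varphi'|\le C(t-s)(T-s)^{p-1}.
\]

A path from $z$ to the source in $\{u_\eps\ge t\}$ stays in $\Omega$ until it leaves $B(z,R)$. On this initial part choose $cR/\delta$ points in $B(z,R/24)$ that are $300\delta$ apart. From each of them a path within distance $5\delta$ leads out of $\Omega$, and hence meets $\{u_\eps\le s\}$. This set is connected, has diameter at least $R$, and $\bar w$ vanishes on it. By Proposition \ref{prop:energy}(1), each chosen point contributes at least $c(t-s)^p$ to the last integral. Thus
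\[
(t-s)^{p-1}\le C(\delta/R)(T-s)^{p-1}.
\]
Since $1/(p-1)=q-1$, this contradicts the hypothesis when $C_0$ is large.

\smallskip\noindent\textbf{Step 3: the limit.}
Let $g=\mathrm{id}$, and let $r\ge C\eps$ be so small that $B(x,150r)$ misses the source or the sink. By symmetry, say it misses the sink. Apply \eqref{eq:harnack} with radius $2r$, with $z$ a minimum point and $T$ the maximum of $u_\eps$ on $B(x,r)$. Let $s$ increase to the minimum on $B(x,150r)$. We get
\[
\osc_{B(x,r)}u_\eps\le(1-1/H)\osc_{B(x,150r)}u_\eps .
\]
By the Arzel\`a--Ascoli argument, a subsequence converges uniformly to a continuous function $u$. It satisfies \eqref{eq:decay}, and equals $1$ on $\partial O_1$ and $0$ on $\partial O_2$. Comparison with a maximum of finitely many cutoffs bounds the total energies, so we may assume that the energy measures converge.

The hypotheses of (H) and (G) on the values of $v$ are strict. They therefore hold for the approximating functions, with $2r$ and $2\delta$ in place of $r$ and $\delta$. Steps 1 and 2 give paths in $\Gamma_\eps$, and their limits are the required continua in $X$. In the same way, each $x$ is joined to $\partial O_1$ by a continuum in $\{u\ge u(x)\}$, and to $\partial O_2$ by a continuum in $\{u\le u(x)\}$. This gives (C).

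The first inequality in \eqref{eq:nu} follows as in \eqref{eq:cacc}. The second follows from Proposition \ref{prop:energy}(1), applied to the super- and sublevel sets of $u_\eps$ at its extreme values on $B(x,2r)$.
\end{proof}

\section{Curvewise non-degeneracy}\label{sec:nondeg}

In this section $v$ denotes any of the functions in Proposition \ref{prop:u}. We will subtract constants from $v$, shifting the allowed levels in (C), (H) and (G) accordingly.

\subsection{Oscillation on balls}

\begin{lemma}\label{lem:ball}
For $\eta\in(0,1)$ there is $C=C(\eta)$ such that the following holds for $m\ge m(\eta)$. If $v(x)\in[1/3,2/3]$ and $F\subset X$ is a continuum of diameter at least $\eta$, then
\[
\min_F|v-v(x)|\le C^q\osc_{B(x,\eta)}v .
\]
\end{lemma}

\begin{proof}
Suppose there is a sequence of counterexamples with $m\to\infty$ and $C\to\infty$. We may assume $x\to x_\infty$ and $F\to F_\infty$. Subtract a constant so that $v(x)=0$; all levels in $[-1/3,1/3]$ are then allowed. Let $S=\min_F|v|\in(0,1]$. By symmetry we may assume $v\ge S$ on $F$.

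A fine subdivision has three vertices in $F_\infty$ and three in $D(x_\infty,\eta/4)$. Its graph is $3$-connected, so Menger's theorem gives three disjoint arcs in $X_\infty$ between these triples. Approximating them, we obtain paths $\gamma_1,\gamma_2,\gamma_3\subset X_m$ from $B(x,\eta/2)$ to $F$. They have bounded length and mutual distances at least $10R$, where $0<R<\eta/10$ is fixed along the sequence.

Put $A=10H$. Since $q\ge2$, we can fix $\delta<R/200$, independent of $m$, with $(C_0\delta/R)^{q-1}<1/A$. Choose a $\delta$-dense set $Y\subset X_m$ that contains the initial points of the $\gamma_i$ and divides these paths into subpaths of diameter at most $\delta$. Its cardinality can be bounded by a fixed number $N$.

Far enough in the sequence, there are $N+1$ disjoint intervals $[t,At]$ strictly between $\osc_{B(x,\eta)}v$ and $S/3$. Choose one of them, $[t,T]$, such that
\begin{equation}\label{eq:gap}
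|v(y)|\notin[t,T]\qquad\text{for all }y\in Y .
\end{equation}
Let $z_i'$ be the first point of $\gamma_i$ where $|v|=T$, and let $z_i\in Y$ be the division point preceding it. Then $|v(z_i)|<t$ and $z_i'\notin B(x,\eta)$.

We claim that there are continua $K_i^\pm\subset B(z_i',3R)$ containing $z_i$ such that
\begin{equation}\label{eq:necks}
K_i^+\subset\{v>-T\}\text{ meets }\{v\ge T\},\qquad K_i^-\subset\{v<T\}\text{ meets }\{v\le-T\}.
\end{equation}
Suppose first that $v(z_i')=T$. Let $K_i^+$ be the subpath from $z_i$ to $z_i'$. The set $\{v>T/2\}$ contains $z_i'$ and $F$. By (H) with levels $-3t$ and $T/2$, a continuum in $B(z_i,200\delta)\cap\{v\le T/2\}$ joins $z_i$ to a point $y$ with $v(y)\le-3t$. Apply (G) to $-v$ at $y$, with levels $t<2t<T$. The density condition holds by \eqref{eq:gap}, and $\{-v<t\}$ contains $B(x,\eta)$. So a continuum in $B(y,R)\cap\{v\le-t\}$ joins $y$ to $\{v\le-T\}$. The union of the two continua is $K_i^-$.

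Suppose next that $v(z_i')=-T$, and take $k\ne i$. The set $\{v\le-T\}$ meets $B(z_k',3R)$, either at $z_k'$ or by the first case. Hence it has diameter at least $7R$, and the same argument applies with the signs reversed. This proves the claim.

For $i=1,2,3$ consider the following continua in $S^2$:
\[
L_i^+=K_i^+\cup\{v\ge T\},\quad L_i^-=K_i^-\cup\{v\le-T\},\quad L_i^0=D(x,\eta/2)\cup(\gamma_i\text{ up to }z_i).
\]
The first two are connected by (C). These continua join $z_i$ to a fixed maximum point of $v$, to a fixed minimum point of $v$, and to $x$. If $i\ne k$ and $\alpha\ne\beta$, then $L_i^\alpha\cap L_k^\beta=\emptyset$. This follows from \eqref{eq:necks}, the separation of the paths $\gamma_i$, and the bound $|v|<T$ on $X\cap L_k^0$.

Replacing the continua by nearby paths, we get a drawing of $K_{3,3}$ in $S^2$ in which edges without a common endpoint are disjoint. By the Hanani--Tutte theorem \cite{Tut} no such drawing exists.
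\end{proof}

\subsection{Oscillation along paths}

\begin{lemma}\label{lem:path}
For $\eta\in(0,1)$ there is $C=C(\eta)$ such that the following holds for $m\ge m(\eta)$. If $E$ is a path of diameter at least $\eta$, and $2/5\le v\le3/5$ on $N_\eta(E)$, then
\[
\osc_{N_{\eta/2}(E)}v\le C^q\osc_Ev .
\]
\end{lemma}

\begin{proof}
Again take a sequence of counterexamples with $m\to\infty$ and $C\to\infty$. Subtract a constant so that $v$ vanishes at a point of $E$; levels in $[-2/5,2/5]$ are then allowed. Let $S\in(0,1/5]$ be the maximum of $|v|$ on $N_{\eta/2}(E)$. The global extrema of $v$ are attained only outside $N_\eta(E)$.

By Lemma \ref{lem:cross} we may assume that $E$ converges to a continuum $E_\infty$ passing two vertices $\tau_1,\tau_2$ of a cell $\Delta$ with $\diam\Delta<\eta/10$. Let $\tau_3$ be the third vertex. Fix a point $y_\infty\in E_\infty\cap\Delta$ other than the three vertices. Fix $r_1<\eta/1000$ such that $X_\infty\cap D(y_\infty,300r_1)$ lies in $\Delta$ and contains none of them. Choose $y\in E$ with $y\to y_\infty$.

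Let $R>0$ be small; it will be fixed at the end, independently of $m$. For $R'\in[R/2,3R/2]$ and large $m$, let $\Sigma_i(R')$ be the part of $X_m\cap\partial D(\tau_i,R')$ on the side of $\Delta$. These cross-sections have diameter at most $\delta=C_1R^2$, where $C_1$ depends only on $\Delta$. For $z\in\Sigma_i(R)$ they cover $B(z,R/2)$. Put
\[
t=3S(2C_0C_1R)^{q-1}.
\]
For small $R$ we have $10Ht<S$. Far enough in the sequence, $|v|<t$ on $E$.

We first show the following.
\begin{equation}\label{eq:horn}
\text{If $\{v<t\}$ meets $\Sigma_i(R')$ for all $R'\in[R/2,3R/2]$, then $v\le2t$ on $\Sigma_i(R)$.}
\end{equation}
Indeed, suppose $v(z)>2t$ with $z\in\Sigma_i(R)$. Apply (G) in $B(z,R/2)$ with levels $t<2t<2S$, noting that $\{v<t\}\supset E$. It gives a point of $B(z,R/2)\subset N_{\eta/2}(E)$ where $v\ge2S$, which is impossible. The same holds for $-v$.

For $i=1,2$, small $R$ and large $m$, the path $E$ meets all the cross-sections $\Sigma_i(R')$. Thus $|v|\le2t$ on $\Sigma_1(R)\cup\Sigma_2(R)$. At $\tau_3$ there are two cases. Either $v$ does not change sign on some $\Sigma_3(R')$, or it changes sign on all of them, and then $|v|\le2t$ on $\Sigma_3(R)$ by \eqref{eq:horn}. After replacing $v$ by $-v$ if necessary, we have in both cases
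\[
v\ge-2t\quad\text{on }\Sigma_1(R)\cup\Sigma_2(R)\cup\Sigma_3(R')
\]
for some $R'$.

These three cross-sections separate the piece $P\subset X_m$ near $\Delta$ from the rest of $X_m$. The minimum of $v$ is attained outside $P$, so (C) gives $v\ge-2t$ on $P$. For small $R$ and large $m$ we have $B(y,200r_1)\subset P$.

If $\{v>5Ht\}$ met $B(y,r_1)$, it would have diameter at least $\eta/2$. Then (H), with levels $-3t$ and $5Ht$, would give a point of $P$ where $v\le-3t$. Hence
\[
\osc_{B(y,r_1)}v\le7Ht .
\]
One of the continua $\{v\ge S\}$ and $\{v\le-S\}$ meets $N_{\eta/2}(E)$, and so has diameter at least $\eta/2$. Lemma \ref{lem:ball}, with $r_1$ in place of $\eta$, gives
\[
S/2\le S-t\le7C(r_1)^qHt=21\,\big(C(r_1)C_0\big)^q(2C_0C_1R)^{q-1}S .
\]
The constants $C(r_1)$, $C_0$ and $C_1$ do not depend on $R$ or $m$, and $q\ge2$. For small $R$ this is a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{thm:chart}}
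Let $B(y,s)$ be $K_0$-thick, and suppose $2/5\le u\le3/5$ on $B(y,2s)$. We claim that
\begin{equation}\label{eq:thicklight}
\omega(y,s)\le C^q\osc_Eu\quad\text{for every path $E\subset B(y,s)$ with $\diam E\ge s/4$.}
\end{equation}
Let $g$ be the element in the definition of thickness, and $v=u\circ g^{-1}$. There is an absolute $\eta>0$ with $\diam gE\ge\eta$ and $N_\eta(gB(y,s))\subset gB(y,2s)$. Fix $x\in gE$. Lemma \ref{lem:path} gives $\osc_{B(x,\eta/2)}v\le C^q\osc_Eu$. For $z\in gB(y,s)$, the continua $\{v\ge v(z)\}$ and $\{v\le v(z)\}$ have diameter at least $\eta$. On one of them the minimum of $|v-v(x)|$ is $|v(z)-v(x)|$. Now Lemma \ref{lem:ball} proves \eqref{eq:thicklight}.

From here on $m$ is fixed and large, and constants may depend on it. Choose $x_0$ in the boundary of $\{u\ge1/2\}$ relative to $X$. Choose $r_0$ so small that $2/5\le u\le3/5$ on $B(x_0,1000r_0)$, and that \eqref{eq:decay} and \eqref{eq:nu} apply at radii up to $2r_0$.

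Let $x,r,E$ be as in the theorem, and put $f(y)=\omega(y,\sigma_r(y))$ for $y\in B(x,4r)$. Applying \eqref{eq:thicklight} to a subpath of $E$ gives $f(x)\le C\osc_{E\cap B(x,r)}u$. Suppose $d(y,y')\le rm^{-3}/10$. Then $B(y',\sigma_r(y)/4)$ lies in both $B(y,\sigma_r(y))$ and $B(y',\sigma_r(y'))$, so \eqref{eq:thicklight} gives $f(y)\le Cf(y')$. Every point of $B(x,2r)$ is reached from $x$ in at most $50m^3$ such steps inside $B(x,4r)$. Summing the increments of $u$ gives the upper bound in \eqref{eq:light}.

In particular $\omega(x,2r)\le C\omega(x,r)$. If $\omega(x,r)$ vanished, iteration would make $u$ constant near $x_0$, contrary to the choice of $x_0$. This completes \eqref{eq:light}. Finally, \eqref{eq:mass} follows from \eqref{eq:nu} and the doubling of $\omega$, after decreasing $r_0$.\qed

\section{The Loewner metric}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The upper bound on $Q_m$ is Lemma \ref{lem:basic}(3). Define a pseudometric on $X$ by
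\[
\theta(x,y)=\inf\{\osc_\gamma u:\ \gamma\subset X\text{ is a path joining $x$ and $y$}\}.
\]
For $x,y$ in a small neighbourhood $U$ of $x_0$ we have
\[
\theta(x,y)\simeq\omega(x,d(x,y)).
\]
The lower bound is \eqref{eq:light}. The upper bound follows by taking a path of length at most $2d(x,y)$. By the doubling of $\omega$ and \eqref{eq:decay}, there are $\alpha,\beta>0$ with
\[
C^{-1}(r/r')^\beta\le\omega(x,r)/\omega(x,r')\le C(r/r')^\alpha\qquad\text{for small }r\le r' .
\]
Thus $\theta$ is a metric on $U$, quasisymmetric to $d$. A small $\theta$-ball of radius $t$ about $x$ lies between two $d$-balls with radii comparable to $r$, where $\omega(x,r)\simeq t$. By \eqref{eq:mass}, its $\nu$-measure is comparable to $t^p$.

We now use the group to pass from $U$ to $X$. Choose a loxodromic element $h\in W_m$ with attracting fixed point in the interior of $U$. Take a M\"obius coordinate in which $h(z)=\zeta z$ with $|\zeta|<1$. Let $Z=X\setminus\{\infty\}\subset\mathbb C$, fix $z_1\in Z\setminus\{0\}$, and set
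\[
t_k=\theta(0,h^kz_1),\qquad\theta_k(x,y)=t_k^{-1}\theta(h^kx,h^ky),\qquad\nu_k(A)=t_k^{-p}\nu(h^kA).
\]
On each bounded subset of $Z$, for large $k$, the metrics $\theta_k$ are quasisymmetric to the Euclidean metric with one fixed distortion function. Also $\theta_k(0,z_1)=1$. A subsequence therefore converges locally uniformly to a metric $\theta_\infty$ on $Z$ that is quasisymmetric to the Euclidean metric. A further subsequence of $\nu_k$ converges weakly. The limit gives mass $\simeq t^p$ to every $\theta_\infty$-ball of radius $t>0$. So $(Z,\theta_\infty)$ is complete, unbounded and Ahlfors $p$-regular. It is connected because a carpet has no cut points.

The sphericalization of $\theta_\infty$ is a metric $\hat\theta$ on $X=Z\cup\{\infty\}$ with
\[
\hat\theta(x,y)\simeq\frac{\theta_\infty(x,y)}{(1+\theta_\infty(0,x))(1+\theta_\infty(0,y))} .
\]
It is quasi-M\"obius equivalent to $\theta_\infty$ \cite[Lemma 2.2]{BoK02}, and it is again Ahlfors $p$-regular \cite{Wil,LS}. The metrics $\hat\theta$ and $d$ are bounded and quasi-M\"obius equivalent, hence quasisymmetrically equivalent. Thus $X$ attains its conformal dimension.

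Finally we apply \cite[Theorem 1.3]{BoK05}. It states that a compact Ahlfors $Q$-regular space of conformal dimension $Q>1$ is Loewner, provided it carries a uniformly quasi-M\"obius action that has no global fixed point and is cocompact on distinct triples. The action of $W_m$ on $(X,\hat\theta)$ has these properties.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
By Selberg's lemma, $W_m$ has a torsion-free subgroup of finite index. The quotient of the convex hull of $X_m$ by this subgroup is a compact hyperbolic manifold with totally geodesic boundary. The conformal dimension of the boundary is a quasi-isometry invariant. Since $1<Q_m\to1$, infinitely many quasi-isometry classes occur.

The Loewner metric supports a $Q_m$-Poincar\'e inequality \cite{HK}. By \cite[Theorems 1.5, 1.8 and 1.11]{ES}, the space is covered up to a null set by $Q_m$-weak charts, these are Cheeger charts, and their dimension is at most $Q_m<2$. Dimension zero does not occur. Indeed, a Loewner metric is bi-Lipschitz to a geodesic metric, and a distance function of the latter has positive pointwise Lipschitz constant everywhere.
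\end{proof}

\end{document}
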